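\documentclass[12pt,a4paper,parskip=half,abstract=true]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{ddd}[theorem]{Definition}
\newtheorem{kor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\Ktop}{K^{\mathrm{top}}}

\title{Coarse embeddings, crossed products, excision and the Baum--Connes conjecture}
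\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a finitely generated group which embeds coarsely into Hilbert space and does not
satisfy the Baum--Connes conjecture with commutative coefficients. Its assembly map is injective
but not surjective, its $\gamma$-element does not act as the identity on the $K$-theory of reduced
crossed products, and its reduced crossed product functor is not exact in $K$-theory.
\end{abstract}

\tableofcontents

\section{Introduction}

Let a countable group $G$ act on a $C^*$-algebra $A$. The algebraic crossed product has a maximal
completion $A\rtimes G$ and a reduced completion $A\rtimes_rG$. The first is characterized by a
universal property, and the second is defined by the regular representations. In \cite{bunke} the
maximal crossed product is exhibited as a colimit of $C^*$-categories, and this description is
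used to show that it preserves exact sequences and excisive squares. The reduced crossed product
has no such description.

The Baum--Connes conjecture with coefficients \cite{bch} asserts that the assembly map
\[
\mu_A:\Ktop_*(G;A)\to K_*(A\rtimes_rG)
\]
is bijective for every separable $A$. The domain of $\mu_A$ is a homotopy colimit of the
$K$-theories of the crossed products by the finite subgroups of $G$ \cite{dl}, \cite{kranz}. The
conjecture therefore predicts that, in $K$-theory, the reduced crossed product has the exactness
and excision properties of a colimit.

A map $F$ from a metric space to a Hilbert space is a coarse embedding if there are functions
$\rho_\pm$ tending to infinity such that
\[
\rho_-(d(x,y))\le\|F(x)-F(y)\|\le\rho_+(d(x,y))\ .
\]
Assume that $G$ admits such an embedding. Then $G$ satisfies the coarse Baum--Connes conjecture
\cite{yu}, and $\mu_A$ is injective for every separable $A$ \cite{sty}. Furthermore, $G$ has a
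$\gamma$-element \cite{tu}, which acts on $K_*(A\rtimes_rG)$ as an idempotent with the same image
as $\mu_A$. It has remained open whether $\mu_A$ is also surjective.

Surjectivity is known if the embedding can be chosen equivariant for an affine isometric action
\cite{hk}, and for hyperbolic groups \cite{laf}. The first case covers the non-exact, coarsely
embeddable groups of \cite{osajda}. The counterexamples of \cite{hls} and \cite{osajda} use
expanders inside the group, and these exclude a coarse embedding. We refer to \cite{survey} for an
overview, and to \cite{ulgen} for the related question whether coarse embeddability implies
exactness in $K$-theory. Counterexamples without coefficients were recently announced in
\cite{oai1} and \cite{oai2}. The group in \cite{oai1} cannot be coarsely embeddable, by
\cite{sty}, and we know of no earlier counterexample which has been shown to be so.

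The following combines Theorems \ref{thm:embed} and \ref{thm:assembly}.

\begin{theorem}[coarse embeddability does not imply the conjecture]\label{thm:main}
There exist a finitely generated group $G$ and a separable commutative $G$-$C^*$-algebra $B$ such
that:
\begin{enumerate}
\item $G$ embeds coarsely into a Hilbert space.
\item The assembly map $\mu_B:\Ktop_*(G;B)\to K_*(B\rtimes_rG)$ is not surjective.
\end{enumerate}
\end{theorem}

The next statement is contained in Corollary \ref{kor:gamma}.

\begin{kor}\mbox{}
\begin{enumerate}
\item The $\gamma$-element of $G$ does not act as the identity on $K_*(B\rtimes_rG)$.
\item The functor $K_*(-\rtimes_rG)$ is not half-exact on separable commutative
$G$-$C^*$-algebras.
\end{enumerate}
\end{kor}

In particular, the conjecture can fail for a group into which no expander embeds, even weakly. Our
group is not exact and the coefficients are non-trivial. We do not decide the conjecture for exact
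groups, nor the conjecture without coefficients for coarsely embeddable groups.

We now explain the argument. In \cite{hls} the conjecture is tested against a single exact
sequence, with the help of a projection coming from a spectral gap. The graphs in our group have
no uniform spectral gap. We test the conjecture against
excision instead.

The group $G$ is a graphical small cancellation group whose relators come in $m$ families. All
families look alike locally, and so all of them are represented over one maximal crossed product
$U=C(Y)\rtimes\F$ by a free group. They give rise to ideals $J_1,\dots,J_m\subseteq J$ of $U$. The
conjecture implies that $J/\bigcap_{i\in I}J_i$ has trivial $K$-theory for every non-empty set $I$
of families. By excision the same would then be true for $J/(J_1+\dots+J_m)$. This contradicts the
following result, which is Proposition \ref{prop:class}.

\begin{prop}[a spectral gap modulo the sum of the ideals]
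The Laplacian of $\F$ has a spectral gap in $U/(J_1+\dots+J_m)$. Its kernel projection defines a
non-zero class in $K_0(J/(J_1+\dots+J_m))$.
\end{prop}

The gap arises as follows. The relators are $\Z/2$-homology covers, which embed coarsely by the
argument of \cite{ags}. The $i$-th family is built so that its representations of low energy are
invariant under an involution $\sigma_i$ of the free group $\F$ of rank five. These involutions
generate $\Aut(\F)$, which has property (T) by \cite{kno}.\footnote{The proof in \cite{kno} is
computer-assisted. We only use the statement.} Hence the trivial representation is the only
irreducible representation of low energy which is common to all families.

Several further ingredients are borrowed. The labellings, and the idea of using homology covers as
relators, come from \cite{osajda}. The expanders come from \cite{sv}, and the small cancellation
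theory from \cite{gs}. To see that the kernel projection has a non-zero class we adapt the use of
the Akemann--Ostrand property in \cite{skandalis}, with a weight function modelled on Ozawa's
treatment of wreath products \cite[Sec.~15.3]{bo}.

Sections \ref{sec:swaps} and \ref{sec:sets} concern the free group only. The group $G$ is defined
in Section \ref{sec:group} and embedded in Section \ref{sec:embed}. Sections \ref{sec:crossed} and
\ref{sec:excision} contain the operator algebraic part of the proof.

\section{Swaps and spectral gaps}\label{sec:swaps}

Throughout, $\F$ is the free group with basis $S=\{s_1,\dots,s_5\}$. We write $|w|$ for the word
length and $B_r$ for the ball of radius $r$ in $\F$.

\begin{ddd}
An automorphism of $\F$ is a swap if there is a basis of $\F$, called adapted, two elements of
which it exchanges while it fixes the other three.
\end{ddd}

\begin{lem}
The group $\Aut(\F)$ is generated by finitely many swaps.
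\end{lem}
\begin{proof}
The swaps form a conjugacy class, so they generate a normal subgroup. It contains all permutations
of $S$. In the quotient the Nielsen transformations $s_j\mapsto s_js_k$ therefore all have the
same image. This image is trivial, since $s_1\mapsto s_1s_3$ is a commutator of
$s_1\mapsto s_1s_2$ and $s_2\mapsto s_2s_3$.

The swap of $s_1$ and $s_1s_2$ is given by $s_1\mapsto s_1s_2$, $s_2\mapsto s_2^{-1}$. Hence the
inversion of a generator has trivial image, too. By Nielsen's theorem the quotient is trivial.
Finitely many swaps suffice because $\Aut(\F)$ is finitely generated.
\end{proof}

We fix generating swaps $\sigma_1,\dots,\sigma_m$ with adapted bases $S_1,\dots,S_m$. We consider
the Laplacian
\[
\Delta:=\sum_{s\in S}(1-u_s)^*(1-u_s)
\]
in $C^*(\F)$. The energy of a vector $\xi$ in a unitary representation $\pi$ is
$\langle\pi(\Delta)\xi,\xi\rangle$. We fix $C\ge1$ such that, for all $i$, the word lengths for $S$
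and $S_i$ differ at most by the factor $C$, and $\sigma_i(\Delta)\le C\Delta$. This is possible
since $(1-u_w)^*(1-u_w)\le|w|^2\Delta$.

Let $\pi$ be a unitary representation of $\F$, and let $\epsilon>0$.

\begin{ddd}\label{def:symmetric}
We call $\pi$ an $(i,\epsilon)$-symmetric representation if:
\begin{enumerate}
\item The spectral projection of $\pi(\Delta)$ for $[0,\epsilon)$ has rank at most one.
\item There is a unitary $V$ with $V\pi(w)V^*=\pi(\sigma_i(w))$ for all $w$ in $\F$.
\end{enumerate}
\end{ddd}

The first condition says that every two-dimensional subspace contains a unit vector of energy at
least $\epsilon$. Both conditions therefore pass to ultraproducts.

\begin{prop}[spectral gap]\label{prop:gap}
For every $\epsilon>0$ there exists $\delta>0$ with the following property. If $\pi$ is weakly
contained in a direct sum of $(i,\epsilon)$-symmetric representations for each $i=1,\dots,m$, then
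the spectrum of $\pi(\Delta)$ is disjoint from $(0,\delta)$.
\end{prop}
\begin{proof}
The group $\Aut(\F)$ has property (T) \cite{kno}. So there is a constant $C_1\ge1$ such that, in
each of its unitary representations, the distance from a vector $v$ to the invariant vectors is at
most $C_1\max_i\|\sigma_iv-v\|$. We set $\delta:=\epsilon/(8CC_1^2)$.

Let $\nu<\delta$ be a point in the spectrum of $\pi(\Delta)$. Extending the corresponding
character of $C^*(1,\pi(\Delta))$ to a pure state, we get an irreducible representation
$(\pi_0,H_0)$ weakly contained in $\pi$ and a unit vector $\xi$ with $\pi_0(\Delta)\xi=\nu\xi$. We
must show that $\nu=0$.

We fix $i$. Since the state of $\xi$ is pure, it is a limit of vector states of
$(i,\epsilon)$-symmetric representations \cite[3.4.1]{dixmier}. By taking an ultraproduct we
realize $\pi_0$ as a subrepresentation of a single $(i,\epsilon)$-symmetric representation, with
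unitary $V$. In this representation the spectral subspace of $\Delta$ for $[0,\epsilon)$ is
$\C\xi$. The energy of $V\xi$ is at most $C\nu$. Consequently
\begin{equation}\label{eq:overlap}
1-|\langle V\xi,\xi\rangle|^2\le C\nu/\epsilon<1\ .
\end{equation}
The subspace $VH_0$ is invariant and irreducible. Its projection commutes with the projection
$P_\xi$ onto $\C\xi$, and it is not orthogonal to $\xi$. Hence it contains $\xi$, and $VH_0=H_0$.
Thus $V$ restricts to an intertwiner between $\pi_0$ and $\pi_0\circ\sigma_i$.

As the $\sigma_i$ generate, for every $\alpha$ in $\Aut(\F)$ there is a unitary $V_\alpha$ on
$H_0$ with $V_\alpha\pi_0(w)V_\alpha^*=\pi_0(\alpha(w))$. It is unique up to a scalar. So
$\alpha\mapsto\Ad V_\alpha$ is a unitary representation on the Hilbert--Schmidt operators. By
\eqref{eq:overlap} the generators move $P_\xi$ by at most $(2C\nu/\epsilon)^{1/2}$. Therefore
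$P_\xi$ has distance less than $1/2$ from an invariant operator.

An invariant operator is fixed by the inner automorphisms, so it is a scalar. The distance from
$P_\xi$ to the scalar Hilbert--Schmidt operators is $(1-1/\dim H_0)^{1/2}$. It follows that
$\dim H_0=1$. Then $\pi_0$ is an $\Aut(\F)$-invariant character, hence trivial, and $\nu=0$.
\end{proof}

\section{Finite $\F$-sets and colourings}\label{sec:sets}

We consider right $\F$-sets. Such a set is a graph with an edge from $x$ to $xs$ for every $s$ in
$S$. A finite $\F$-set carries the uniform probability measure, and $\F$ acts on its
$\ell^2$-space by $(u_w\xi)(x)=\xi(xw)$.

Let $\rho:\F\to SL_2(\Z)$ identify $\F$ with a subgroup of index four in the free group generated
by $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. Let $\mathrm{sgn}_i:\F\to\{\pm1\}$ be
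the parity of the word length for $S_i$. Using the adjoint representation we define
\[
\tau_i:\F\to GL_7(\Z)\ ,\quad
\tau_i(w):=\Ad\rho(w)\oplus\Ad\rho(\sigma_i(w))\oplus\mathrm{sgn}_i(w)\ .
\]

Let $p$ be a large prime, and let $p'<2p$ be the next prime. We let $X_{p,i}$ be the image of
$\tau_i$ modulo $pp'$. The homomorphism $\rho$ induces a surjection from $\F$ onto
$L_p:=PSL_2(\Z/p)$, which factors over $X_{p,i}$. We denote the girth of the graph $L_p$ by $g(p)$.

\begin{lem}\label{lem:expanders}
There are $c,\kappa>0$ such that for all large $p$ and all $i$ we have:
\begin{enumerate}
\item\label{it:gap} The spectrum of $\Delta$ on the orthogonal complement of the constants in
$\ell^2(X_{p,i})$ is contained in $[\kappa,\infty)$.
\item $g(p)\ge c\log p$, and the diameter of $L_p$ is at most $c^{-1}\log p$.
\item The group $X_{p,i}$ contains $z:=1\oplus1\oplus(-1)$ and has at most $128p^{12}$ elements.
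The fibres of $X_{p,i}\to L_p$ have at least $p$ elements.
\end{enumerate}
\end{lem}
\begin{proof}
By \cite[Thm.~1]{sv}, the reductions of a finitely generated subgroup of $GL_d(\Z)$ modulo
square-free integers form a family of expanders if the identity component of its Zariski closure is
perfect. For $\tau_i(\F)$ this component is a connected subgroup of $PGL_2\times PGL_2$ which maps
onto both factors. So it is perfect. This gives the first assertion and the bound for the
diameter.

The bound for the girth is the argument of \cite{margulis}. A non-trivial $w$ in the kernel of
$\F\to L_p$ satisfies $\rho(w)\ne\pm1$. Hence $\rho(w)$ has an entry of absolute value at least
$p-1$, while the entries grow at most exponentially in $|w|$.

The image of $X_{p,i}$ in the first two blocks is a subdirect product of two copies each of the
simple groups $L_p$ and $L_{p'}$. It is therefore perfect and maps onto $L_p\times L_{p'}$. This
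implies the last assertion.
\end{proof}

We now define the graphs which will be our relators. We fix $p$ and $i$, and write
$\sigma:=\sigma_i$. The kernel $N$ of $\F\to X_{p,i}$ is $\sigma$-invariant. We choose $w_0$ in
$\F$ with image $z$, and set $j:=w_0\sigma$ in $\F\rtimes\langle\sigma\rangle$. Then $j$
normalizes $N$, and $j^2=w_0\sigma(w_0)$ belongs to $N$. So $P:=N\cup Nj$ is a group. The subgroup
$M$ generated by the squares in $P$ has finite index in $P$ and is contained in $N$. The quotient
$P/M$ is an elementary abelian $2$-group.

\begin{ddd}
We define the finite $\F$-set $R_{p,i}:=M\backslash\F$.
\end{ddd}

The map $R_{p,i}\to X_{p,i}$ is a normal covering with deck group $N/M$. In particular the girth
of $R_{p,i}$ is at least $g(p)$. The element $j$ acts on $R_{p,i}$ by $Mw\mapsto Mw_0\sigma(w)$.
This map is an involution, it commutes with the deck group, and it satisfies
\begin{equation}\label{eq:j}
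j(xw)=j(x)\sigma(w)\ .
\end{equation}

The next lemma is the argument of \cite{ags}, applied in the adapted basis.

\begin{lem}\label{lem:walls}
There are maps $F$ from the graphs $R_{p,i}$ to Hilbert spaces such that
\[
C^{-1}\min\{d(x,y),g(p)/2\}\le\|F(x)-F(y)\|^2\le C\,d(x,y)\ .
\]
In particular, the graphs $R_{p,i}$ embed coarsely with common control functions.
\end{lem}
\begin{proof}
The group $\F\rtimes\langle\sigma\rangle$ acts from the left on the Cayley tree $T$ of $(\F,S_i)$
and preserves the orientations of its edges. An element $h$ of $P\setminus N$ exchanges the two
classes of the bipartition of $T$, since $\mathrm{sgn}_i(w_0)=-1$. So it fixes no vertex and
inverts no edge. Hence $h$ is hyperbolic, and its translation length is half of that of the
non-trivial element $h^2$ of $N$. It follows that $P$ acts freely on $T$, and that
$\Theta:=P\backslash T$ has girth at least $g(p)/(2C)$.

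The graph $M\backslash T$ has the vertex set $R_{p,i}$. It is the covering of $\Theta$ with deck
group $H_1(\Theta;\Z/2)$. We let $d'$ denote its metric. For a vertex $x$ we choose a path from a
base point to $x$, and we let $F(x)$ be the indicator function of the set of edges of $\Theta$
which its image traverses an odd number of times. This does not depend on the path, and
$\|F(x)-F(y)\|^2\le d'(x,y)$.

Assume that $\|F(x)-F(y)\|^2$ is smaller than the girth of $\Theta$. Then the support of
$F(x)-F(y)$ contains no cycle. It is therefore a simple, possibly empty, path between the images
of $x$ and $y$. The lift of this path starting at $x$ ends at $y$. Hence
$d'(x,y)\le\|F(x)-F(y)\|^2$. The estimates follow since $d$ and $d'$ differ at most by the factor
$C$.

For the last assertion we use that every graph is finite and that $g(p)\to\infty$.
\end{proof}

We set $\epsilon:=\kappa/100$.

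\begin{lem}\label{lem:symmetric}
The representation of $\F$ on $\ell^2(R_{p,i})$ is a direct sum of $(i,\epsilon)$-symmetric
representations.
\end{lem}
\begin{proof}
We decompose $\ell^2(R_{p,i})$ into the eigenspaces $H_\chi$ for the characters $\chi$ of the deck
group $N/M$. Composition with $j$ preserves $H_\chi$. By \eqref{eq:j} it provides the unitary in
Definition \ref{def:symmetric}.

Let $\xi$ be a unit vector in $H_\chi$ of energy less than $\epsilon$. Then $|\xi|$ is a function
on $X_{p,i}$ of energy less than $\epsilon$. By Lemma \ref{lem:expanders}.\ref{it:gap} its
variance is at most $1/100$. Hence
\[
\big\||\xi|-1\big\|_2\le\sqrt2/10\ ,\qquad\big\||\xi|^2-1\big\|_1\le3/10\ .
\]
Assume that all unit vectors in the span of two orthonormal vectors $\xi,\eta$ in $H_\chi$ have
energy less than $\epsilon$. We apply the second estimate to the four vectors
$(\xi+\omega\eta)/\sqrt2$ with $\omega^4=1$. By polarization we get $\|\xi\bar\eta\|_1\le6/10$.
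But the first estimate gives $\|\xi\bar\eta\|_1=\langle|\xi|,|\eta|\rangle\ge96/100$. This
contradiction verifies the rank condition.
\end{proof}

We next colour the graphs. Given primes $p_1<p_2<\cdots$ we abbreviate $L_n:=L_{p_n}$,
$X_{n,i}:=X_{p_n,i}$, $R_{n,i}:=R_{p_n,i}$ and $g_n:=g(p_n)$. We let $D_n$ be the largest diameter
of the graphs $R_{l,i}$ with $l\le n$.

\begin{prop}\label{prop:colours}
There exist primes $p_1<p_2<\cdots$, a finite set $\Sigma'$, a finite cyclic group $\Sigma''$, and
maps $c'_n:L_n\to\Sigma'$ and $c''_{n,i}:X_{n,i}\to\Sigma''$ with the following properties. Here
$X_{n,i}$ is coloured by $\Sigma:=\Sigma'\times\Sigma''$ using both maps.
\begin{enumerate}
\item\label{it:lacunary} We have $g_1\ge100$ and $g_{n+1}\ge100\,nD_n^2$.
\item\label{it:recognition} Let $w$ be a reduced word with $|w|\ge g_n/20$. If $x$ in $X_{n,i}$
and $x'$ in $X_{n',i'}$ are such that $xv$ and $x'v$ have the same colour for all prefixes $v$ of
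$w$, then $(n,i,x)=(n',i',x')$.
\item\label{it:equi} For every map $\beta:B_n\to\Sigma''$ and every fibre of $X_{n,i}\to L_n$, the
proportion of points $x$ in this fibre with $c''_{n,i}(xw)=\beta(w)$ for all $w$ in $B_n$ lies
between the two numbers $(1\pm\frac1{n+1})|\Sigma''|^{-|B_n|}$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Sigma''$ have order $k$, where $k^{1/3}\ge20e^{520/c}$. For a large prime $p$ we colour the
points of $\bigsqcup_iX_{p,i}$ independently and uniformly by $\Sigma''$. There are at most
$p^{13}$ such points. We set $h:=\lceil g(p)/20\rceil$.

We consider distinct points $x,x'$ and a reduced word of length $h$. The pairs $\{xv,x'v\}$, where
$v$ runs over the prefixes, have two elements each, and each of them meets at most two of the
others. So at least $h/3$ of them are pairwise disjoint. The probability that all pairs are
monochromatic is thus at most $k^{-h/3}$. The probability that this happens for some $x,x'$ and
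some word is at most $p^{26}10^hk^{-h/3}\le2^{-h}$.

We now fix $n$. If $g(p)>2n$, then the sets $xB_n$ for $x$ in one fibre over $L_p$ are pairwise
disjoint copies of $B_n$. There are at most $mp^3$ fibres, each with at least $p$ points. By
Hoeffding's inequality, the probability that \ref{it:equi} fails tends to zero as $p\to\infty$.

We can therefore choose $p_n$ and $c''_{n,i}$ inductively such that \ref{it:lacunary} and
\ref{it:equi} hold, and such that \ref{it:recognition} holds for $n=n'$.

The graphs $L_n$ have degree $10$, bounded ratio of diameter and girth, and the numbers
$\lfloor g_n/20\rfloor>1$ increase strictly. For such a sequence, \cite[Thm.~2.7]{osajda} provides
a labelling of the oriented edges by a finite set such that the label of a reduced path of length
at least $g_n/20$ in $L_n$ occurs on no other path in $\bigsqcup_lL_l$. We let $c'_n(x)$ be the
list of the labels of the ten oriented edges leaving $x$, indexed by $S\cup S^{-1}$. Then the
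hypothesis of \ref{it:recognition} forces $n=n'$.
\end{proof}

We fix these data, and we pull the colouring back to $R_{n,i}$.

\section{From coloured graphs to the group $G$}\label{sec:group}

We consider the finite alphabet $\cA:=S\times\Sigma\times\Sigma$. The edge of $R_{n,i}$ from $x$
to $xs$ is labelled by the triple consisting of $s$, the colour of $x$, and the colour of $xs$.

\begin{ddd}
The group $G$ is generated by $\cA$, subject to the relations given by the labels of the closed
paths in the graphs $R_{n,i}$. We let $\Gamma$ denote its Cayley graph.
\end{ddd}

The labelling is reduced. By Proposition \ref{prop:colours}.\ref{it:recognition}, a reduced path
of length at least $g_n/20$ in $R_{n,i}$ is determined by its label up to a deck transformation
over $X_{n,i}$. Deck transformations preserve labels. Hence $\bigsqcup_{n,i}R_{n,i}$ satisfies the
graphical small cancellation condition $Gr'(1/20)$ of \cite[Sec.~2.2]{gs}.

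A relator of type $(n,i)$ is the image $R$ of a label-preserving map $R_{n,i}\to\Gamma$. For such
an $R$ we write $g_R:=g_n$.

\begin{lem}\label{lem:relators}\mbox{}
\begin{enumerate}
\item\label{it:convex} Every label-preserving map $R_{n,i}\to\Gamma$ is an isometric embedding
with convex image.
\item\label{it:piece} A reduced path contained in two distinct relators $R,R'$ has length less
than $\min\{g_R,g_{R'}\}/20$.
\end{enumerate}
\end{lem}
\begin{proof}
The first assertion is \cite[Lem.~2.15]{gs}. Assume that $R$ and $R'$ share a longer path. Then
they have the same type, and the two preimages of the path differ by a deck transformation. Two
label-preserving maps to $\Gamma$ which agree at one vertex are equal. Hence $R=R'$.
\end{proof}

The same argument shows that the type of a relator is well-defined. The group $G$ acts
transitively, with finite stabilizers, on the relators of each type.

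We choose a spanning tree of $\Gamma$ in which the path $\alpha_t$ from $t$ to $1$ is a geodesic
of $\Gamma$ for every $t$ in $G$. Once two such paths meet they continue together.

Let $t,t'$ be adjacent vertices, and let $v$ be the first common vertex of $\alpha_t$ and
$\alpha_{t'}$. We assume that $v\notin\{t,t'\}$.

\begin{lem}[ladders]\label{lem:ladder}
There are relators $R_1,\dots,R_k$ and decompositions of the parts of $\alpha_t$ and $\alpha_{t'}$
up to $v$ into consecutive subpaths $\beta_1,\dots,\beta_k$ and $\beta'_1,\dots,\beta'_k$ such
that $\beta_j$ and $\beta'_j$ lie in $R_j$ and have length at least $g_{R_j}/3$.
\end{lem}
\begin{proof}
We consider two paths from $t'$ to $v$. One follows $\alpha_{t'}$. The other crosses the edge to
$t$ and then follows $\alpha_t$. Together they form a simple closed path. The length of a subpath
of either side exceeds the distance of its end points by at most two.

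By \cite[Lem.~2.4]{gs} the closed path bounds a disc diagram in which every face $\Pi$ maps to a
simple closed path in a relator, and in which every interior arc of $\Pi$ has length less than
$|\partial\Pi|/20$. An arc of $\Pi$ on one side has length at most $|\partial\Pi|/2+1$, and
$|\partial\Pi|\ge100$. So interior faces have at least seven arcs, and a face whose only exterior
arc lies in one side has at least four interior arcs.

Strebel's classification of bigons \cite[Thm.~2.12]{gs} now says that the diagram is a linear
chain of faces. The boundary of each face consists of one subpath of each side and at most two
interior arcs. Each of the two subpaths therefore has length at least $\frac25|\partial\Pi|-1$.
After removing the edge from $t'$ to $t$ the lengths are still at least $|\partial\Pi|/3$.
\end{proof}

\section{Coarse embeddability of $G$}\label{sec:embed}

\begin{theorem}\label{thm:embed}
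The group $G$ embeds coarsely into a Hilbert space.
\end{theorem}

By \cite[Prop.~2.1]{dg} it suffices to construct, for every $N\ge20$, unit vectors
$(\xi_t)_{t\in G}$ in a real Hilbert space such that:
\begin{enumerate}
\item $\langle\xi_t,\xi_{t'}\rangle\ge1-17/N$ whenever $t$ and $t'$ are adjacent.
\item $\langle\xi_t,\xi_{t'}\rangle\to0$ uniformly as $d(t,t')\to\infty$.
\end{enumerate}
The proof of the theorem is completed at the end of this section, after two lemmas. If $\alpha_t$
soon runs for a long way through a large relator, then we use the embedding of that relator.
Otherwise we average along $\alpha_t$ as in a tree.

We fix $N$ and set $D:=D_N$ and $\ell:=ND^2$. A relator of type $(n,i)$ is called small if
$n\le N$, and large otherwise. Small relators have diameter at most $D$. Large relators satisfy
$g_R\ge100\ell$ by Proposition \ref{prop:colours}.\ref{it:lacunary}.

The position of a vertex $u$ of $\alpha_t$ is $\pos_t(u):=d(t,u)=d(t,1)-d(u,1)$. If $t,t'$ are
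adjacent, $u$ lies on $\alpha_t$ and $u'$ lies on $\alpha_{t'}$, then
\begin{equation}\label{eq:pos}
|\pos_t(u)-\pos_{t'}(u')|\le d(u,u')+1\ .
\end{equation}
By convexity a relator $R$ which meets $\alpha_t$ does so in a subpath. We let $s_R(t)$ be the
position of its first vertex and $o_R(t)$ be its length. We call $R$ long for $t$ if
$o_R(t)\ge g_R/4$. Lemma \ref{lem:relators}.\ref{it:piece} implies:
\begin{equation}\label{eq:unique}
\text{At most one large relator $R$ is long for $t$ and satisfies $s_R(t)\le3\ell$.}
\end{equation}
Indeed, two of them would share the part of $\alpha_t$ between the positions $3\ell$ and
$\min\{g_R,g_{R'}\}/4$.

Let $\chi$ be $0$ on $[0,\frac14]$ and $1$ on $[\frac13,\infty)$, and let $\psi$ be $1$ on $[0,1]$
and $0$ on $[2,\infty)$. In between, both functions are affine. For a large relator $R$ we set
\[
w_R(t):=\chi\big(o_R(t)/g_R\big)\,\psi\big(s_R(t)/\ell\big)\ ,
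\]
and $w_R(t):=0$ if $R$ misses $\alpha_t$. By \eqref{eq:unique} at most one of these numbers is
non-zero. We put $w_0(t):=1-\sum_Rw_R(t)$.

Let $t,t'$ be adjacent, and let $v$ be the first common vertex of $\alpha_t$ and $\alpha_{t'}$.

\begin{lem}\label{lem:weights}
For every large relator $R$ we have $|w_R(t)-w_R(t')|\le5/N$.
\end{lem}
\begin{proof}
We can assume that $w_R(t)>0$. If $v\in\{t,t'\}$, then $s_R$ and $o_R$ change by at most one. So
we assume that we are in the situation of Lemma \ref{lem:ladder}.

If $R_j$ is small, then $\beta_j$ has length at most $D$, and by Lemma
\ref{lem:relators}.\ref{it:piece} it is not contained in $R$. Hence a subpath of $\alpha_t\cap R$
which is covered by such $\beta_j$ has length less than $2D$. The same holds on $\alpha_{t'}$.

Assume first that some $R_j$ is large, and take the first such $j$. Let $u,u'$ be the initial
vertices of $\beta_j,\beta'_j$. They lie in the small relator $R_{j-1}$ or are equal to $t,t'$, so
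$d(u,u')\le D$. By the previous paragraph $\pos_t(u)\le s_R(t)+2D\le3\ell$. Now \eqref{eq:unique}
gives $R_j=R$. Therefore $o_R(t)$ and $o_R(t')$ are both at least $g_R/3$. Moreover, $s_R(t)$ lies
between $\pos_t(u)-2D$ and $\pos_t(u)$, and similarly for $t'$. By \eqref{eq:pos} we get
$|s_R(t)-s_R(t')|\le3D+1$.

Assume now that all $R_j$ are small. Then $\alpha_t\cap R$ ends beyond $v$. If $v\notin R$, then
$\alpha_{t'}\cap R=\alpha_t\cap R$. If $v\in R$, then both subpaths have the same end and begin
less than $2D$ before $v$. So $s_R$ changes by at most $2D+1$ and $o_R$ by at most $2D$.

In all cases $|w_R(t)-w_R(t')|\le4D/\ell+24D/g_R\le5/N$.
\end{proof}

We prolong all paths $\alpha_t$ beyond $1$ by one fixed auxiliary ray, which lies in no relator. A
marker for $t$ is a small relator which is long for $t$. We let $E_t$ be the set consisting of:
\begin{enumerate}
\item the markers $R$ for $t$ with $s_R(t)<\ell$,
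\item those of the first $\ell$ edges of $\alpha_t$ which lie in no marker for $t$.
\end{enumerate}
The position of an element of $E_t$ is the position of its first vertex on $\alpha_t$. By Lemma
\ref{lem:relators}.\ref{it:piece} distinct elements have distinct positions. Since a marker
contains at most $D$ edges of $\alpha_t$, we have $|E_t|\ge\ell/D$.

\begin{lem}\label{lem:events}
If $w_0(t)>0$, then $|E_t\setminus E_{t'}|\le7D$.
\end{lem}
\begin{proof}
We discard the elements of $E_t$ whose position is within $D$ of $\pos_t(v)$ or is at least
$\ell-2D-2$. There are at most $7D$ of them. We show that the remaining elements belong to
$E_{t'}$.

Consider an element whose position exceeds $\pos_t(v)+D$. A small relator containing its first
vertex misses $v$. By convexity such a relator meets $\alpha_t$ and $\alpha_{t'}$ in the same
subpath. Positions change by at most one. So the element belongs to $E_{t'}$.

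Now consider an element whose position is less than $\pos_t(v)-D$. Then Lemma \ref{lem:ladder}
applies. If $\beta_j$ begins at a position at most $\ell$, then $R_j$ is small, since otherwise
$w_{R_j}(t)=1$. These $R_j$ are markers for both $t$ and $t'$. Our element is therefore not an
edge, but a marker $R$, and $\alpha_t\cap R$ is covered by these $\beta_j$.

If $R$ were different from all these $R_j$, then by Lemma \ref{lem:relators}.\ref{it:piece} it
would contain none of these $\beta_j$ completely, and we would get $o_R(t)<2g_R/20$. Hence $R$ is
one of them. It is a marker for $t'$, and $s_R(t')\le s_R(t)+D+1<\ell$ by \eqref{eq:pos}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embed}]
Let $\eta_t$ be the indicator function of $E_t$, normalized in $\ell^2$. If $t,t'$ are adjacent
and $w_0(t),w_0(t')>0$, then Lemma \ref{lem:events} gives
\[
\langle\eta_t,\eta_{t'}\rangle\ge1-7D^2/\ell=1-7/N\ .
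\]
If $d(t,t')>2\ell+D$, then $\eta_t$ and $\eta_{t'}$ are orthogonal.

For every large relator $R$ we transport the map $F$ of Lemma \ref{lem:walls} to $R$. We choose
unit vectors $\zeta_R(x)$, $x\in R$, with
\[
\langle\zeta_R(x),\zeta_R(y)\rangle=\exp\big(-\tau\|F(x)-F(y)\|^2\big)\ .
\]
Here $\tau>0$ is independent of $R$, and so small that this number is at least $1-7/N$ for
$d(x,y)\le4\ell+1$. By Lemmas \ref{lem:walls} and \ref{lem:relators}.\ref{it:convex} the scalar
product tends to zero as $d(x,y)\to\infty$, uniformly in $R$.

If $w_R(t)>0$, then we let $x_R(t)$ be the first vertex of $\alpha_t$ in $R$. Its distance from
$t$ is at most $2\ell$. We define the unit vector
\[
\xi_t:=w_0(t)^{1/2}\eta_t\oplus\bigoplus_Rw_R(t)^{1/2}\zeta_R(x_R(t))\ .
\]
Then $\langle\xi_t,\xi_{t'}\rangle\to0$ uniformly as $d(t,t')\to\infty$.

For adjacent $t,t'$ at most two relators contribute. By Lemma \ref{lem:weights} the probability
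vectors $w_\bullet(t)$ and $w_\bullet(t')$ have $\ell^1$-distance at most $20/N$. Consequently
\[
\langle\xi_t,\xi_{t'}\rangle\ge(1-7/N)\sum_\bullet\min\{w_\bullet(t),w_\bullet(t')\}
\ge(1-7/N)(1-10/N)\ge1-17/N\ .\qedhere
\]
\end{proof}

\section{Crossed products}\label{sec:crossed}

In this section we express certain reduced crossed products by $G$ in terms of ideals in one
maximal crossed product by $\F$.

We let $\F$ act by left translations on $Y:=\Sigma^\F=(\Sigma')^\F\times\Omega$, where
$\Omega:=(\Sigma'')^\F$. We set
\[
U:=C(Y)\rtimes\F\ .
\]
A point $x$ of a coloured $\F$-set has a pattern $y_x$ in $Y$, which sends $w$ to the colour of
$xw$. By the universal property of $U$ we get representations $\pi_{n,i}$ on $\ell^2(R_{n,i})$
with
\[
(\pi_{n,i}(fu_w)\xi)(x)=f(y_x)\xi(xw)\ .
\]

Let $Z\subseteq(\Sigma')^\F$ be the set of limit points, as $n\to\infty$, of the patterns of
points of $L_n$. It is non-empty, closed and invariant. By Proposition
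\ref{prop:colours}.\ref{it:equi}, for every $i$ the set of limit points of the patterns of points
of $R_{n,i}$ is $Z\times\Omega$.

Let $I$ be a non-empty subset of $\{1,\dots,m\}$.

\begin{ddd}
We define the following closed ideals of $U$:
\begin{enumerate}
\item $J:=\ker\big(U\to C(Z\times\Omega)\rtimes_r\F\big)$,
\item $J_i:=\{a\in U\mid\lim_n\|\pi_{n,i}(a)\|=0\}$,
\item $J_I:=\bigcap_{i\in I}J_i$.
\end{enumerate}
\end{ddd}

Let $\cR_I$ be the $G$-set of relators of the types $(n,i)$ with $i$ in $I$. For $x$ in $G$ and
$b$ in $\cA$ we let $e_{x,b}$ in $\ell^\infty(\cR_I)$ be the indicator function of the set of
relators containing the edge with label $b$ starting at $x$. These projections generate a
separable commutative $G$-$C^*$-algebra $A_I$.

By Lemma \ref{lem:relators}.\ref{it:piece} no relator is contained in another one. So the product
of the projections for all edges of $R$ is the indicator function of $\{R\}$. We thus have an
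exact sequence
\begin{equation}\label{eq:sequence}
0\to c_0(\cR_I)\to A_I\stackrel{q_I}{\longrightarrow}Q_I\to0\ ,
\end{equation}
which defines $Q_I$. The failure of exactness after forming reduced crossed products is measured
by
\[
\cN_I:=\ker(q_I\rtimes_rG)\big/\big(c_0(\cR_I)\rtimes_rG\big)\ .
\]

\begin{prop}\label{prop:corner}
We have $J_I\subseteq J$, and $J/J_I$ is isomorphic to a full corner of $\cN_I$.
\end{prop}
\begin{proof}
Let $e$ in $A_I$ be the indicator function of the set of relators containing $1$. It is the sum of
the $e_{1,b}$ over the labels $b$ with first entry $s_1$. Every $e_{x,b}$ is dominated by a
translate of $e$, so $e$ is a full projection in $A_I\rtimes_rG$.

The regular representation associated to a relator $R$ acts on $\ell^2(G)$ by
\[
(fu_g\xi)(x)=f(x^{-1}R)\xi(xg)\ .
\]
Taking one $R$ of each type we get a faithful representation of $A_I\rtimes_rG$. The projection
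$e$ cuts $\ell^2(G)$ down to $\ell^2(R)$. Hence
\[
e(A_I\rtimes_rG)e\subseteq\prod_{n,\,i\in I}B(\ell^2(R_{n,i}))\ .
\]

We claim that this corner is the image of $\pi_I:=\prod_{n,\,i\in I}\pi_{n,i}$. For $s$ in $S$,
the sum of $e_{1,b}u_b$ over the labels $b$ with first entry $s$ is $\pi_I(u_s)$. The indicator
function of a colour is a sum of projections $e_{1,b}$. So the image of $\pi_I$ is contained in
the corner.

Conversely, let $f$ be a finite product of projections $e_{x,b}$, and let $g$ be in $G$. By Lemma
\ref{lem:relators}.\ref{it:convex}, for $x$ in $R$ the restriction of $y_x$ to a sufficiently
large ball, independent of $R$, determines the following data: the number $f(x^{-1}R)$, whether
$xg$ belongs to $R$, and in this case an element $w$ of $B_{d(1,g)}$ which moves $x$ to $xg$
inside $R$. So $efu_ge$ is the image of a finite sum $\sum_wf_wu_w$ with locally constant $f_w$.
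This proves the claim.

Only finitely many relators of each type contain $1$. Therefore the unit of each factor of the
product belongs to $c_0(\cR_I)$, and $e(c_0(\cR_I)\rtimes_rG)e$ consists of the elements of the
corner whose components tend to zero in norm. Its preimage under $\pi_I$ is $J_I$.

Let $E_\F:U\to C(Y)$ and $E_G:A_I\rtimes_rG\to A_I$ be the canonical expectations. If $w\ne1$ and
$g_n>|w|$, then $w$ has no fixed point on $R_{n,i}$. It follows that
\[
E_G(\pi_I(a))-\pi_I(E_\F(a))\in c_0(\cR_I)
\]
for all $a$ in $U$. The expectations on reduced crossed products are faithful. So $\pi_I(a)$ maps
to zero in $Q_I\rtimes_rG$ if and only if $\pi_I(E_\F(a^*a))$ belongs to $c_0(\cR_I)$. This
happens if and only if $E_\F(a^*a)$ vanishes on $Z\times\Omega$, that is, if and only if $a$
belongs to $J$. Thus $J_I\subseteq J$, and $\pi_I$ induces $J/J_I\cong e\cN_Ie$.
\end{proof}

We now construct a homomorphism which is shared by all families. We equip $\Omega$ with its Haar
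measure and set $H:=L^2(\Omega)$. The algebra
\[
\cM:=\prod_nB(\ell^2(L_n))\Big/\bigoplus_nB(\ell^2(L_n))
\]
is unital and stably finite. The coloured sets $L_n$ provide a covariant representation of
$C((\Sigma')^\F)$ in $\cM$. We take its tensor product with the Koopman representation of
$C(\Omega)$ on $H$ and get
\[
\Phi:U\to\cM\otimes_{\min}B(H)\ .
\]

\begin{lem}\label{lem:Phi}\mbox{}
\begin{enumerate}
\item\label{it:vanish} $\Phi$ vanishes on $J_i$ for every $i$.
\item\label{it:compact} $\Phi(J)$ is contained in $\cM\otimes K(H)$.
\item\label{it:kernel} $\Phi(\Delta)$ is not invertible.
\end{enumerate}
\end{lem}
\begin{proof}
We start with Assertion \ref{it:vanish}. Let $\Phi_n$ be the corresponding representation on
$\ell^2(L_n)\otimes H=L^2(L_n\times\Omega)$. Let $P_r$ be the finite rank projection of $H$ onto
the functions depending only on the coordinates in $B_r$. We consider a finite sum
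$a=\sum_wf_wu_w$ with locally constant $f_w$. Then
\begin{equation}\label{eq:norm}
\|\Phi(a)\|=\sup_r\limsup_n\|(1\otimes P_r)\Phi_n(a)(1\otimes P_r)\|\ .
\end{equation}

We map $x$ in $R_{n,i}$ to the pair consisting of its image in $L_n$ and the $\Omega$-component of
$y_x$. On locally constant functions, the pull-back along this map intertwines $\Phi_n(a)$ and
$\pi_{n,i}(a)$. By Proposition \ref{prop:colours}.\ref{it:equi} it changes the squared norms of
vectors in $\ell^2(L_n)\otimes P_nH$ by a factor between $1\pm\frac1{n+1}$.

For fixed $r$ and large $n$, the operator $\Phi_n(a)$ maps $\ell^2(L_n)\otimes P_rH$ into
$\ell^2(L_n)\otimes P_nH$. So \eqref{eq:norm} gives
$\|\Phi(a)\|\le\limsup_n\|\pi_{n,i}(a)\|$. By continuity this holds for all $a$ in $U$.

We now show Assertion \ref{it:compact}. The characters $\phi$ of the compact group $\Omega$ form
an orthonormal basis of $H$. We regard them as finitely supported functions from $\F$ to the dual
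of $\Sigma''$. Let $m_\phi(w):=1+|w|$ for $w$ in $\supp\phi$, and $m_\phi(w):=0$ otherwise. We set
$\zeta_\phi:=m_\phi/\|m_\phi\|_1$, and $\zeta_\phi:=\delta_1$ for the trivial character.

As $\phi$ leaves every finite set, we have $\|m_\phi\|_1\to\infty$. Since
$|\supp\phi|\le|B_r|+\|m_\phi\|_1/r$ for every $r\ge1$, we also have
$|\supp\phi|/\|m_\phi\|_1\to0$. For fixed $w$ in $\F$ and a fixed character $\phi_0$ we have
\[
\|wm_\phi-m_{w\phi}\|_1\le|w|\,|\supp\phi|\ ,\qquad
\|m_{\phi_0\phi}-m_\phi\|_1\le\|m_{\phi_0}\|_1\ .
\]
Hence $\|w\zeta_\phi-\zeta_{w\phi}\|_1$ and $\|\zeta_{\phi_0\phi}-\zeta_\phi\|_1$ tend to zero.

We define the isometry
\[
W:H\to H\otimes\ell^2(\F)\ ,\quad\phi\mapsto\phi\otimes\zeta_\phi^{1/2}\ .
\]
Let $\lambda$ be the left regular representation. By the above, the operators
$(u_w\otimes\lambda_w)W-Wu_w$ and $(\phi_0\otimes1)W-W\phi_0$ send the basis to orthogonal
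families whose norms tend to zero. So they are compact.

Let $\Phi'$ be given by $fu_w\mapsto\Phi(fu_w)\otimes\lambda_w$. It follows that
\[
(1\otimes W)^*\Phi'(a)(1\otimes W)-\Phi(a)\in\cM\otimes K(H)
\]
for all $a$ in $U$. The restriction of $\Phi$ to $C(Y)$ factors over $C(Z\times\Omega)$. By Fell's
absorption principle $\Phi'$ therefore vanishes on $J$. This proves Assertion \ref{it:compact}.

Finally, $\Phi(\Delta)$ annihilates the non-zero projection given by the constant functions on the
spaces $L_n\times\Omega$.
\end{proof}

We abbreviate $J_+:=J_1+\dots+J_m$. This is a closed ideal contained in $J$.

\begin{prop}\label{prop:class}
The point $0$ is isolated in the spectrum of $\Delta$ in $U/J_+$. Its spectral projection $\fp$
belongs to $J/J_+$, and the class $[\fp]$ in $K_0(J/J_+)$ is not zero.
\end{prop}
\begin{proof}
We represent $U/J_+$ faithfully. For each $i$ this representation vanishes on $J_i$. So its
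restriction to $\F$ is weakly contained in $\bigoplus_n\ell^2(R_{n,i})$. By Lemma
\ref{lem:symmetric} and Proposition \ref{prop:gap} the spectrum of $\Delta$ misses an interval
$(0,\delta)$. Hence $\fp$ is defined by continuous functional calculus.

Since $\F$ is not amenable, $\Delta$ is invertible in $C^*_r(\F)$, and therefore in $U/J$. This
shows that $\fp$ belongs to $J/J_+$.

By Lemma \ref{lem:Phi} the homomorphism $\Phi$ factors over $U/J_+$ and maps $J/J_+$ to
$\cM\otimes K(H)$, and $\Phi(\fp)\ne0$. As $\cM$ is stably finite, a non-zero projection in
$\cM\otimes K(H)$ has a non-zero class in $K_0$.
\end{proof}

\section{Excision and the assembly map}\label{sec:excision}

We call a $C^*$-algebra acyclic if both of its $K$-groups vanish.

Let $A$ be a $C^*$-algebra, and let $A_1,\dots,A_k$ be closed ideals of $A$.

\begin{lem}[excision]\label{lem:excision}
If $A/\bigcap_{i\in I}A_i$ is acyclic for every non-empty $I\subseteq\{1,\dots,k\}$, then
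$A/(A_1+\dots+A_k)$ is acyclic.
\end{lem}
\begin{proof}
We argue by induction on $k$, the case $k=1$ being trivial. We set $A':=A_1+\dots+A_{k-1}$. The
lattice of closed ideals is distributive, so $A'\cap A_k=\sum_{i<k}(A_i\cap A_k)$. By the
induction hypothesis $A/A'$ and $A/(A'\cap A_k)$ are acyclic.

The two surjections
\[
A/(A'\cap A_k)\to A/A'\ ,\qquad A/A_k\to A/(A'+A_k)
\]
have isomorphic kernels. The first kernel is acyclic, and so is $A/A_k$. Hence $A/(A'+A_k)$ is
acyclic.
\end{proof}

\begin{kor}\label{kor:defect}
There is a non-empty $I\subseteq\{1,\dots,m\}$ such that $\cN_I$ is not acyclic.
\end{kor}
\begin{proof}
Otherwise all $J/J_I$ are acyclic by Proposition \ref{prop:corner} and Morita invariance. Then
Lemma \ref{lem:excision} contradicts Proposition \ref{prop:class}.
\end{proof}

We fix such an $I$. We let
\[
B:=\{(a,f)\in A_I\oplus C_0((0,1],Q_I)\mid f(1)=q_I(a)\}
\]
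be the mapping cone of the map $q_I$ in \eqref{eq:sequence}. It is a separable commutative
$G$-$C^*$-algebra. We have an exact sequence
\begin{equation}\label{eq:cone}
0\to c_0(\cR_I)\stackrel{\iota}{\longrightarrow}B\to C_0((0,1],Q_I)\to0
\end{equation}
whose quotient is equivariantly contractible.

\begin{theorem}\label{thm:assembly}
The assembly map $\mu_B$ is not surjective.
\end{theorem}
\begin{proof}
Crossed products by finite groups are exact. Hence $\iota$ induces an isomorphism on
$K_*(-\rtimes G')$ for every finite subgroup $G'$ of $G$. An equivariant homomorphism with this
property induces an isomorphism on $\Ktop_*(G;-)$, see \cite{ceo} or \cite{mn}.

The algebra $c_0(\cR_I)$ is a direct sum of algebras induced from finite subgroups, so its
assembly map is bijective \cite{mn}. By naturality, $\mu_B$ is therefore identified with
\begin{equation}\label{eq:iota}
K_*(\iota\rtimes_rG):K_*(c_0(\cR_I)\rtimes_rG)\to K_*(B\rtimes_rG)\ .
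\end{equation}

The reduced crossed product preserves inclusions. So $B\rtimes_rG$ is a subalgebra of the mapping
cone of $q_I\rtimes_rG$. It contains $C_0((0,1),Q_I\rtimes_rG)$ and maps onto $A_I\rtimes_rG$.
Hence it is equal to this mapping cone.

Since $q_I\rtimes_rG$ is surjective, the inclusion of its kernel into its mapping cone is an
isomorphism in $K$-theory. Thus \eqref{eq:iota} is identified with the map induced by
\[
c_0(\cR_I)\rtimes_rG\to\ker(q_I\rtimes_rG)\ .
\]
This is the inclusion of an ideal with quotient $\cN_I$. By Corollary \ref{kor:defect} we conclude
that $\mu_B$ is not bijective.

On the other hand, $\mu_B$ is injective by Theorem \ref{thm:embed} and \cite[Thm.~6.1]{sty}.
\end{proof}

Together with Theorem \ref{thm:embed} this proves Theorem \ref{thm:main}.

\begin{kor}\label{kor:gamma}\mbox{}
\begin{enumerate}
\item The $\gamma$-element of $G$ does not act as the identity on $K_*(B\rtimes_rG)$.
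\item The functor $K_*(-\rtimes_rG)$ sends \eqref{eq:cone} to a sequence which is not exact in the
middle.
\item The group $G$ is not exact and does not have the Haagerup property.
\end{enumerate}
\end{kor}
\begin{proof}
The $\gamma$-element exists by Theorem \ref{thm:embed} and \cite{tu}, and it acts as an idempotent
with the same image as $\mu_B$. This gives the first assertion.

For the second assertion we note that \eqref{eq:iota} is not surjective, while the third term of
the sequence vanishes. It follows that $G$ is not exact. By \cite{hk} a group with the Haagerup
property has bijective assembly maps for all separable coefficients.
\end{proof}

\end{document}
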